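\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ER}{\exists\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}

\title{Partitioning, Covering and Packing a Simple Polygon\\ With Unit Squares Is $\ER$-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How hard is it to cut a simple polygon $P$ into as few pieces as possible, if each piece has to fit in a unit square that may be rotated freely?
A $21$-approximation algorithm is known [Abrahamsen and Rasmussen, SODA, 2025].
That paper asks whether the problem is NP-hard, and whether some covering problem with pieces of bounded size is complete for the existential theory of the reals, $\ER$.

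We answer both questions.
Deciding if a simple polygon can be covered by $k$ unit squares is $\ER$-complete, and deciding if it can be partitioned into $k$ pieces that fit in unit squares is $\ER$-hard.
The same construction shows that it is $\ER$-complete to decide if $k$ unit squares can be packed into a simple polygon.
Previously, the axis-aligned problems were known to be NP-hard [Abrahamsen and Stade, FOCS, 2024], and packing was known to be $\ER$-complete for specially designed pieces of several shapes [Abrahamsen, Miltzow and Seiferth, TheoretiCS, 2024].
Our results hold when $k$ is given in unary and all coordinates have $O(\log k)$ bits.
We also obtain, unconditionally, polygons for which no optimal solution can be written in rational coordinates with polynomially many bits.
\end{abstract}

\section{Introduction}

Suppose that a large flat shape $P$ is to be made from square sheets of one standard size.
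One part is cut from each sheet, and we want to use as few sheets as possible.
There is usually no reason to give all the parts the same orientation, and turning them can save sheets.
We show that this freedom makes the problem as hard as solving an arbitrary system of polynomial equations over the reals.

Throughout the paper, a \emph{unit square} may have any position and orientation, and a \emph{small piece} is a connected polygon that is contained in a unit square.
Given a simple polygon $P$ with rational corners and an integer $k$ in unary, we consider four questions.
\begin{itemize}
\item Square cover: Is $P$ contained in the union of $k$ unit squares?
\item Piece cover: Is $P$ the union of $k$ small pieces?
\item Partition: Is $P$ the union of $k$ pairwise interior-disjoint small pieces?
\item Packing: Does $P$ contain $k$ pairwise interior-disjoint unit squares?
\end{itemize}

The third is the \emph{rotated square partitioning problem} of Abrahamsen and Rasmussen~\cite{AR}, who gave constant-factor approximations for this and five other notions of small pieces.
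Abrahamsen and Stade~\cite{AS} proved that the last three problems are NP-hard if the squares must be axis-aligned.
Among the questions that close~\cite{AR} are whether NP-hardness extends to the other notions, and whether a covering problem with a size constraint can be $\ER$-complete.
The obstacle noted there is that the known $\ER$-hardness proofs for covering~\cite{AAM,Ab} use long pieces to connect distant parts of the polygon.

Recall that $\ER$ is the class of problems that reduce in polynomial time to deciding if a system of polynomial equations and inequalities with integer coefficients has a real solution.
It contains NP and is widely believed to be larger; see~\cite{SCM}.
We reduce from the $\ER$-complete problem \textsc{ETR-Inv}, which is defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:cover}
Given an instance $\Phi$ of \textsc{ETR-Inv}, we can in polynomial time construct an integer $k$ in unary and a simple polygon $P$ with $O(\log k)$-bit coordinates such that
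\begin{enumerate}
\item if $\Phi$ is satisfiable, then $P$ can be partitioned into $k$ small pieces, each a simple polygon with $O(1)$ corners, and
\item if $\Phi$ is not satisfiable, then $P$ is not contained in any union of $k$ unit squares.
\end{enumerate}
Square cover and piece cover are $\ER$-complete, and partition is $\ER$-hard.
\end{theorem}

Because of the gap between the two cases, it does not matter whether pieces may be degenerate, as in~\cite{AR}, or even disconnected.
We know of no earlier minimum partitioning problem that is $\ER$-hard for polygons without holes.

Changing one sign in the construction, and adjusting its corners, turns covering into packing.

\begin{theorem}\label{thm:pack}
Packing $k$ unit squares into a simple polygon is $\ER$-complete, even if the coordinates have $O(\log k)$ bits.
\end{theorem}

Abrahamsen, Miltzow and Seiferth~\cite{AMS} proved that packing convex polygons with at most seven corners into a square is $\ER$-complete.
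Their reduction is built from pieces of special shapes, and they remark that their techniques do not seem to extend to rectangles.
In Theorem~\ref{thm:pack} the container is a simple polygon, but there is only one piece shape, and it is the square.

The reductions also have a consequence that needs no assumption from complexity theory.

\begin{corollary}\label{cor:bits}
For infinitely many $k$, there is a simple polygon with $O(k)$ corners and $O(\log k)$-bit coordinates whose optimal partitions have $k$ pieces, and in each of them some corner has a coordinate that is irrational or has denominator at least $2^{2^{k^{\Omega(1)}}}$.
The same statement holds for square covers and for packings.
\end{corollary}

\subsection{Other related work}

For axis-aligned squares, Aamand et al.~\cite{Aetal} showed that optimal piece covers and partitions have the same size, gave a PTAS that also handles holes, and proved logarithmic hardness of approximation in three dimensions.
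Browne and Kasthurirangan~\cite{BK} gave constant-factor approximations for pieces of bounded geodesic radius and improved the factor of~\cite{AR} for geodesic diameter.

Covering a simple polygon with star-shaped or convex pieces is $\ER$-complete~\cite{AAM,Ab}, whereas the corresponding partitioning problems can be solved in polynomial time~\cite{ABNZ,CD}.
Packing and covering with rotated unit squares are also classical topics in discrete geometry, where $P$ is usually a larger square; see for instance~\cite{EG,DLT}.

\subsection{Technical overview}

Our polygon is a very slight perturbation of a polyomino with $k$ cells.
So little area can be wasted that every solution has one square close to each cell.
Using a tiny amount of slack to identify the pieces is the idea of \emph{fingerprinting} from~\cite{AMS}.
From~\cite{AS} we take the idea of sending information along rows and columns of squares that cross each other and end at the boundary, so that no holes are needed.
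The proof then has three main steps.

\begin{enumerate}
\item We make the rows and columns carry real numbers.
In an ordinary grid, a row and a column cannot slide independently without opening gaps and creating overlaps where they cross.
We therefore skew the grid slightly.
Skewing it one way avoids all gaps, and skewing it the other way avoids all overlaps.
Short slanted edges of $P$ pass values between rows and columns, which gives exact linear inequalities in two variables.

\item We create a single nonlinear gadget, the \emph{node}.
It is one square at the boundary that can trade horizontal slack for vertical slack by tilting.
The resulting inequality in three variables is saddle-shaped.
When there is no horizontal slack, the square cannot tilt and the node copies a value exactly.

\item We show that planar networks of nodes are $\ER$-hard.
The saddle lets us bend a value in either direction, and with bent inputs we cancel the curvature of the saddle itself.
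This gives addition and squaring up to errors of third order.
Following Miltzow and Schmiermann~\cite{MS}, we make these errors harmless by working at a doubly exponentially small scale.
Their theorem assumes exact addition and does not give planar instances, so we prove what we need directly.
\end{enumerate}

The third step is carried out first, in Section~\ref{sec:network}.
Section~\ref{sec:polygon} describes the polygon, and Sections~\ref{sec:sound} and~\ref{sec:complete} prove the two directions of the reduction.

\section{Preliminaries}\label{sec:prelim}

An instance $\Phi$ of \textsc{ETR-Inv} is a set of equations of the forms $X_i=1$, $X_i+X_j=X_l$ and $X_iX_j=1$.
It is \emph{satisfiable} if it has a solution with all variables in $[1/2,2]$.
Deciding this is $\ER$-complete~\cite{AAM}.
Let $N$ be the length of $\Phi$, which we assume to be larger than a suitable constant, and put $M=2^{N^2}$.

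We use the following special case of a bound by Jeronimo, Perrucci and Tsigaridas~\cite{JPT}.
If a polynomial of degree at most $4$, with integer coefficients bounded by $H$, has a positive minimum on $[1/2,2]^n$, then the minimum is at least $(2H)^{-2^{O(n)}}$.
Applying this to the sum of the squared errors in $\Phi$ gives the next lemma.

\begin{lemma}\label{lem:gap}
If an assignment with values in $[1/2,2]$ satisfies every equation of $\Phi$ up to an error of $N^{O(1)}2^{-M}$, then $\Phi$ is satisfiable.
\end{lemma}

The construction has a small parameter $s=N^{-c_0}$, where the integer constant $c_0$ is fixed in Section~\ref{sec:polyomino}.
Constants in $O(\cdot)$ do not depend on $s$ or $\Phi$.
A rational number is \emph{short} if it has $O(\log(1/s))$ bits.
We treat a \emph{covering version} and a \emph{packing version} in parallel.

\paragraph*{The node function.}
The following functions describe a square tilted by an angle $\theta$; their geometric meaning appears in Lemma~\ref{lem:node}.
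In the covering version, let $\sigma=1$ and $s'=s$, and define
\begin{align*}
W(\theta,r)&=1-\sec\theta+\bigl(\sec\theta+(s-r)\tan\theta\bigr)\tan\theta,\\
V(\theta,r)&=r-1+\sec\theta+(s-r)\tan\theta.
\end{align*}
In the packing version, let $\sigma=3s/4$ and $s'=s/4$, let $W(\theta,r)=\sec\theta-1+(1-2s)\tan\theta$, and let $V(\theta,r)$ be the solution $v$ of the linear equation
\begin{equation}\label{eq:V}
\bigl((1+r)\cos\theta+s\sin\theta-1\bigr)(\sin\theta-\sigma\cos\theta)
+(1+v\cos\theta-s\sin\theta)(\cos\theta+\sigma\sin\theta)=1.
\end{equation}
In both versions, let $\varphi=\varphi(\ell,r)$ be the solution near $0$ of $W(\varphi,r)=\ell+r$, and put
\[
f(\ell,r)=V(\varphi,r).
\]

\begin{lemma}\label{lem:f}
The following holds for $|\ell|,|r|\le s^2$ and $|\theta|\le 3s^2$.
\begin{enumerate}
\item[(a)] $W$ and $V$ are strictly increasing in $\theta$. The angle $\varphi$ has the sign of $\ell+r$, and $\varphi=O(|\ell+r|)$.
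\item[(b)] $f(-r,r)=\sigma r$. If $\ell+r\ge0$, then $f(\ell,r)\le\sigma r+\sigma(\ell+r)/2$.
\item[(c)] $f_\ell,f_r\ge s/5$ and $f_{\ell\ell}>0>f_{rr}$. All derivatives of $f$ of order at most three are $O(1)$.
\item[(d)] There is a short $\ell_0\in[s^5,3s^5]$ such that $f$ and its first and second derivatives at $(\ell_0,0)$ are short, and these numbers can be computed in polynomial time.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $s$ as a variable too, and write $O_j$ for an analytic function that vanishes to order $j$ at the origin.
In both versions we have $W(0,r)=0$, $V(0,r)=\sigma r$, and
\[
W=\theta+O_2,\qquad V=\sigma r+(s'-r)\theta+\theta^2/2+O_3.
\]
For~\eqref{eq:V}, this is because the first product is $r(\theta-\sigma)+O_3$ and the second is $1+v(1+O_2)-(s-\sigma)\theta-\theta^2/2+O_3$.
By the implicit function theorem, $\varphi=\ell+r+O_2$, so
\[
f=\sigma r+s'(\ell+r)+(\ell^2-r^2)/2+O_3.
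\]
In the given range, first derivatives of $O_3$ are $O(s^2)$ and second derivatives are $O(s)$.
Thus $V_\theta$ and $f_\ell$ are $s'+O(s^2)$, while $f_r=\sigma+s'+O(s^2)$, $f_{\ell\ell}=1+O(s)$ and $f_{rr}=-1+O(s)$.
In particular $f_\ell\le\sigma/2$, and (a)--(c) follow.
For (d), let $\ell_0=W(\theta_0,0)$, where $\tan(\theta_0/2)=s^5$.
All the numbers in question are then fixed rational functions of $s$ with rational coefficients.
\end{proof}

\paragraph*{Networks.}
A \emph{network} is a plane multigraph whose vertices, called \emph{nodes}, have degree three.
Each end of an edge is a \emph{port} and holds a real number.
The ports of a node are named $\ell,m,r$ in counterclockwise order, and the node requires that
\begin{equation}\label{eq:node}
\ell+r\ge0\qquad\text{and}\qquad m+f(\ell,r)\ge0.
\end{equation}
An edge with ports $p,p'$ requires that $\alpha p+\alpha'p'\le c$.
Here $\alpha,\alpha'>0$ and $c$ are short numbers that belong to the edge, and $|c|\le s^4\max(\alpha,\alpha')$.
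A \emph{solution} assigns values in $[-s^2,s^2]$ to the ports so that all requirements hold.
It is \emph{small} if the values are in $[-s^4,s^4]$.

\section{Constructing the network}\label{sec:network}

In this section we prove the following lemma.

\begin{lemma}\label{lem:network}
We can in polynomial time construct a network that has a small solution if $\Phi$ is satisfiable, and no solution otherwise.
Its number of nodes is bounded by a polynomial in $N$ that does not depend on $c_0$.
\end{lemma}

\subsection{A plane system of inequalities}

An \emph{elementary inequality} has the form
\[
t_1+t_2+t_3+\kappa t_1^2\ge0,\qquad\kappa\in\{-1,0,1\},
\]
where each \emph{term} $t_i$ is a variable times one of $0,\pm\frac12,\pm1,\pm2$.
For instance, $y\le x^2$ can be written as $x-x-y+x^2\ge0$.
The incidence graph of a system of such inequalities has an edge between an inequality and a variable for each nonzero term.

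\begin{lemma}\label{lem:plane}
We can in polynomial time construct a system $\Psi$ of elementary inequalities, with a plane incidence graph and a distinguished variable $\eps$, such that the following holds.
\begin{enumerate}
\item[(a)] If $\Phi$ is satisfiable, then for each value of $\eps$ in $(0,1/4]$, the system $\Psi$ has a solution with all variables in $[-8\eps,8\eps]$.
\item[(b)] If an assignment with values in $[-1,1]$ and $\eps>0$ violates each inequality of $\Psi$ by at most $2^{-M}\eps^2$, then $\Phi$ is satisfiable.
\end{enumerate}
\end{lemma}

\begin{proof}
We represent $X_i$ by $x_i=\eps X_i$ and require $\eps/2\le x_i\le2\eps$.
The linear equations of $\Phi$ become $x_i=\eps$ and $x_i+x_j=x_l$.
An equation $X_iX_j=1$ becomes $(x_i+x_j)^2=x_i^2+x_j^2+2\eps^2$, which we split into additions and squarings using new variables.
We write each equation as two elementary inequalities.

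Draw the incidence graph with polynomially many crossings.
We remove the crossings by means of additions, an idea from~\cite{DKMR,LMM}.
Follow each edge away from its variable and insert a new copy of the variable after each crossing.
The inequality at the end of the edge uses the last copy.
A crossing now has four neighbours $x,y,x',y'$ in cyclic order, where $x'$ should equal $x$ and $y'$ should equal $y$.
We put a new variable $z$ at the crossing, and in the four angles around it we put the inequalities
\[
x+y\le z,\qquad z\le y+x',\qquad x'+y'\le z,\qquad z\le y'+x.
\]
The resulting graph is plane, and (a) holds with exact copies and $z=x+y$.

If these four inequalities are violated by at most $\omega$, then $|x-x'|\le2\omega$ and $|y-y'|\le2\omega$.
In the situation of (b), the inequalities we had before removing crossings are therefore violated by at most $N^{O(1)}2^{-M}\eps^2$.
The numbers $x_i/\eps$ then satisfy $\Phi$, and lie in $[1/2,2]$, up to errors of $N^{O(1)}2^{-M}$.
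We move each to the nearest point of $[1/2,2]$ and apply Lemma~\ref{lem:gap}.
\end{proof}

\subsection{Computing with a saddle}

Let $a_0=f_\ell(\ell_0,0)$ and $b_0=f_r(\ell_0,0)$, and define
\[
F(x,y,z)=z+f(\ell_0+x/a_0,\,y/b_0)-f(\ell_0,0).
\]
Put $\rho=s^7$.
By Lemma~\ref{lem:f}, on $[-2\rho,2\rho]^3$ the function $F$ is increasing in each argument, and
\[
F(x,y,z)=x+y+z+q(x,y)+O\bigl(s^{-3}(|x|+|y|)^3\bigr),
\]
where $q$ is a quadratic form with $q(1,0)>0>q(0,1)$.
We write $q=A_1x^2+A_2y^2+A_3(x+y)^2$.
The coefficients $A_i$ are short and of size $O(s^{-2})$.

A \emph{saddle system} is a plane multigraph whose vertices are variables and constraints $F(x,y,z)\ge0$.
Each such constraint is joined to its variables in the counterclockwise order $x,z,y$.
Every other edge joins two variables $x,y$ and carries an inequality $\alpha x+\beta y\le c$ with short coefficients, where $\alpha\beta\ne0$, $\max(|\alpha|,|\beta|)=1$ and $|c|\le s^5$.
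Loops give bounds on a single variable, and we always include the bounds $-\rho\le x\le\rho$.
Two parallel edges give a linear equation.
Using auxiliary variables, we can therefore also use $0$ and short multiples of variables as arguments of $F$.

\begin{lemma}\label{lem:soft}
There is a number $K=s^{-O(1)}$ with the following property.
For any elementary inequality $h=t_1+t_2+t_3+\kappa t_1^2\ge0$, there is a saddle system of constant size that has variables $t_1,t_2,t_3$ on its outer face, in any prescribed cyclic order, and satisfies the following, where $\mu=\max_i|t_i|$.
\begin{enumerate}
\item[(a)] In every solution, $h\ge-K\mu^3$.
\item[(b)] Any values with $\mu\le1/K$ and $h\ge K\mu^3$ extend to a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, $O^*(\cdot)$ hides a factor $s^{-O(1)}$.
We first show that for any short number $a$, we can impose a constraint
\[
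w\le g_a(x),\qquad\text{where}\quad g_a(x)=x+ax^2+O^*(|x|^3).
\]
For $a=0$, we use $w\le x$.
For $a>0$, we use $F(\lambda x,0,-\lambda w)\ge0$ with $\lambda=a/q(1,0)$.
For $a<0$, we use $F(0,\lambda x,-\lambda w)\ge0$ with $\lambda=a/q(0,1)$.
In both cases $\lambda>0$, and dividing by $\lambda$ gives the claimed form.
The argument $0$ is a private variable and can be drawn on either side.
Since $|\lambda x|\le\rho$ in a solution, we have $|g_a(x)|\le2|x|$.

Rename $t_1,t_2,t_3$ as $x_1,x_2,x_3$ in the way that suits the prescribed cyclic order, so that $h=\sum_i(x_i+\kappa_ix_i^2)$.
We impose $w_i\le g_{\kappa_i-A_i}(x_i)$ for $i=1,2,3$, and $F(w_1,w_2,w_3)\ge0$.
Let $G$ be the value of $F$ when each $w_i$ equals its upper bound.
Since $F$ is increasing, $G\ge0$ in every solution.
Conversely, if $G\ge0$ and $\mu\le1/K$ for a large enough $K$, then this choice of the $w_i$ is a solution, as all auxiliary variables are in $[-\rho,\rho]$.
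Finally,
\begin{align*}
G&=h+A_3\bigl((x_1+x_2)^2-x_3^2\bigr)+O^*(\mu^3)\\
&=\bigl(1+A_3(x_1+x_2-x_3)\bigr)\bigl(h+O^*(\mu^3)\bigr),
\end{align*}
and the first factor is in $[1/2,2]$.
\end{proof}

We denote this gadget by $h\succeq0$.
Its three terms are tied to their variables by linear equations.

\begin{lemma}\label{lem:saddle}
We can in polynomial time construct a saddle system that has a solution if and only if $\Phi$ is satisfiable.
It has a variable $\eps$ such that $0<\eps\le2^{-M}$ in every solution.
\end{lemma}

\begin{proof}
Let $\gamma$ be a fixed power of $s$ with $\gamma\le s\rho/K$.
A \emph{chain from $y$}, where $y\in\{\gamma^2,\gamma^5\}$, consists of variables $y_0,\dots,y_{N^2}$ with $y_0=y$ and
\[
0\le y_{i+1}\le y_i,\qquad y_i-y_i-\tfrac12y_{i+1}+y_i^2\succeq0,\qquad y_i-y_i+2y_{i+1}-y_i^2\succeq0.
\]
In these gadgets, $K\mu^3\le8Ky_i^3\le y_i^2/3$.
Hence $y_{i+1}=y_i^2$ gives a solution, and every solution has $y_i^2/3\le y_{i+1}\le3y_i^2$.
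The last variable of the chain can thus take the value $y^M$, and it always lies in $[(y/3)^M,(3y)^M]$.
A chain can be drawn in the plane with its last variable on the outer face.

We now modify the system $\Psi$ of Lemma~\ref{lem:plane}.
We make $\eps$ the last variable of a chain from $\gamma^2$.
We replace each inequality $t_1+t_2+t_3+\kappa t_1^2\ge0$ by
\[
t_1+t_2+w+\kappa t_1^2\succeq0\qquad\text{and}\qquad t_3+\tau-w\succeq0,
\]
where $w$ is new and $\tau$ is the last variable of a new chain from $\gamma^5$.
For each variable $x$ that belongs to $\Psi$ or is one of the variables $w$, we require $|x|\le20\eps_x$, where $\eps_x$ is the last variable of a new chain from $\gamma^2$.
No chain is shared, so the system is plane.

Suppose that $\Phi$ is satisfiable.
Let all chains square exactly, so that $\eps=\eps_x=\gamma^{2M}$ and $\tau=\gamma^{5M}$.
Take the solution from Lemma~\ref{lem:plane}(a) and let $w=t_3+\tau/2$.
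In both gadgets, $h\ge\tau/2\ge K(20\gamma^{2M})^3\ge K\mu^3$, so we get a solution.

Conversely, consider any solution.
In the two gadgets we have $\mu\le40(3\gamma^2)^M$.
Each inequality of $\Psi$ is therefore violated by at most
\[
(3\gamma^5)^M+2K\cdot40^3(27\gamma^6)^M\le2(3\gamma^5)^M\le2(27\gamma)^M\eps^2\le2^{-M}\eps^2,
\]
where we used $\eps\ge(\gamma^2/3)^M$.
By Lemma~\ref{lem:plane}(b), $\Phi$ is satisfiable.
\end{proof}

\subsection{Making variables from nodes}

\begin{proof}[Proof of Lemma~\ref{lem:network}]
We replace each variable $x$ of the saddle system by a \emph{ring} of nodes.
The ring has a node called a \emph{tap} for each end of an edge at $x$, in clockwise order.
The tap is \emph{positive} if that end has a positive coefficient in a linear inequality.
All other taps, including those for constraints $F\ge0$, are \emph{negative}.
Immediately before and after each negative tap, we insert a node called a \emph{reverser}.

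We join the port $\ell$ of each node to the next node in clockwise order.
If the next node is a tap, we use its port $r$ and require $\ell+r_{\mathrm{next}}\le0$.
If it is a reverser, we use its port $m$ and require $\ell+m_{\mathrm{next}}/\sigma\le0$.
Since ports come in the counterclockwise order $\ell,m,r$, the free port $m$ of a tap points out of the ring, and the free port $r$ of a reverser points into it.
We join the two reversers around each negative tap by a \emph{chord} that requires $r+r'\le0$.

Consider a solution, and add up the inequalities of the ring edges and twice those of the chords:
\[
\sum_{\text{taps}}(\ell+r)+\sum_{\text{reversers}}(\ell+m/\sigma+2r)\le0.
\]
By~\eqref{eq:node} and Lemma~\ref{lem:f}(b), the summand of a reverser is at least $(\ell+r)/2$, and $\ell+r\ge0$ at every node.
So all these inequalities are tight.
Hence $r=-\ell$ at every node, and $m/\sigma=\ell$ at every reverser.
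As we go around the ring, $\ell$ is unchanged when we enter a tap and changes sign when we enter a reverser.
There is thus a number $x$ such that $\ell=x$ at the positive taps and $\ell=-x$ at the negative ones.
Since $f(\ell,-\ell)=-\sigma\ell$, the remaining requirements are
\begin{equation}\label{eq:tap}
m/\sigma\ge x\ \text{ at positive taps},\qquad m/\sigma\ge-x\ \text{ at negative taps}.
\end{equation}
Conversely, for any $x\in[-\rho,\rho]$, these port values satisfy the ring, with equality in~\eqref{eq:tap}.

An inequality $\alpha x+\beta y\le c$ becomes an edge between the free ports $m,m'$ of its two taps, requiring $|\alpha|m/\sigma+|\beta|m'/\sigma\le c$.
A constraint $F(x,y,z)\ge0$ becomes a node.
Its ports are joined to the free ports $m_x,m_z,m_y$ of its three taps by edges that require
\[
\ell+\frac{m_x}{\sigma a_0}\le\ell_0,\qquad m+\frac{m_z}{\sigma}\le-f(\ell_0,0),\qquad r+\frac{m_y}{\sigma b_0}\le0.
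\]
In a solution of the network, \eqref{eq:tap} shows that all linear inequalities hold, including the bounds $|x|\le\rho$.
It also gives $\ell\le\ell_0+x/a_0$, $r\le y/b_0$ and $m\le z-f(\ell_0,0)$.
As $f$ is increasing, $F(x,y,z)\ge m+f(\ell,r)\ge0$.

Given a solution of the saddle system, we choose equality in~\eqref{eq:tap} and in the three inequalities above.
Then $m+f(\ell,r)=F(x,y,z)\ge0$ and $\ell+r\ge s^5-O(\rho/s)>0$.
All port values are $O(s^5)$, so the solution is small.
The network has $O(N^2)$ nodes for each variable and inequality of $\Psi$, and $\Psi$ does not depend on $s$.
\end{proof}

\section{Constructing the polygon}\label{sec:polygon}

\subsection{Drawing the network along a line}\label{sec:combs}

Take a polygonal drawing of the network with polynomially many segments, in which the nodes have distinct heights and the edges leave each node downwards, in the order $\ell,m,r$ from left to right.
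Draw a serpentine curve that passes from left to right just below each node, returning from right to left between these passes.
Now deform the plane so that this curve becomes the $x$-axis.
All nodes are then above the axis, and the edges cross the axis polynomially many times.
By repeatedly turning one crossing into three, we ensure that every edge crosses it at least $2N+2$ times.

We call the crossings \emph{feet} and place them at $x=10,20,30,\dots$.
The axis cuts the drawing into parts that we call \emph{combs}.
A comb is a node with three feet $\ell,m,r$ from left to right, an \emph{upper arc} with two feet, or a \emph{lower arc} with two feet.
Every foot belongs to one comb on each side.
The \emph{span} of a comb is the interval from its first to its last foot.
Spans on the same side are nested or disjoint, and a foot of a comb is never in the span of a comb nested inside it.
The \emph{depth} of a comb is the number of spans on its side that contain its own, counting itself.

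Each foot will hold a real number, and a node requires~\eqref{eq:node} of its feet.
We distribute the inequality of an edge over its arcs as follows.
Scale the inequality and name its ports so that it reads $p+\lambda p'\le c$ with $\lambda\le1$ and $|c|\le s^4$.
Let $p=v_0,v_1,\dots,v_{2t+1}=p'$ be the feet along the edge.
Since $\lambda$ is short and $t\ge N$, we can write $\lambda=\lambda_1\cdots\lambda_t$ with short factors $\lambda_j\in[1/2,1]$, all but one of them equal to $1/2$ or $1$.
The lower and upper arcs require
\[
v_{2j}+v_{2j+1}\le0\qquad\text{and}\qquad v_{2j-1}+\lambda_jv_{2j}\ge-c_j,
\]
respectively, where $c_1=c$ and the other $c_j$ are $0$.
Together these imply $p+\lambda p'\le c$.
Conversely, a small solution of the network extends to all feet, with values in $[-2s^4,2s^4]$: start from $p'$ and choose equality for every arc except the one at $p$.

In summary, an arc with left foot $v$ and right foot $v'$ requires
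\begin{equation}\label{eq:arc}
v+\lambda v'\ge c\quad\text{(upper arc)}\qquad\text{or}\qquad v+v'\le0\quad\text{(lower arc)},
\end{equation}
where from now on $\lambda\in[1/2,2]$ and $c\in[-2s^4,2s^4]$ denote short numbers that belong to the arc.
For nodes and lower arcs, we put $\lambda=1$ and $c=0$.

\subsection{The polyomino}\label{sec:polyomino}

The \emph{cell} $(i,j)$ is the square $[i,i+1]\times[j,j+1]$.
Our polyomino $Q$ contains the cells $(i,0)$ for $i$ from $0$ to ten beyond the last foot.
For an upper comb with span $[i,i']$ and depth $d$, we add the cells with indices in $[i,i']\times[1,2d]$.
For a lower comb, we add those with indices in $[i,i']\times[-2d,-1]$.
In the covering version, we leave out the cell $(i',2d)$ of each upper comb and the cell $(i,-2d)$ of each lower comb.
Then $Q$ is a simple polygon.

Let $k$ be the number of cells of $Q$.
It is at least $N$, and it is bounded by a polynomial in $N$ that does not depend on $c_0$.
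We fix $c_0$ so that $s\le k^{-10}$.

A \emph{row} or \emph{column} is a maximal horizontal or vertical run of cells of $Q$, and both are called \emph{lanes}.
The column of each foot is \emph{active}.
Each comb of depth $d$ has its own row at height $\pm2d$, and this row is also \emph{active}.
All other lanes are \emph{static}.
A cell in two active lanes is a \emph{crossing}.
Note that every cell next to a crossing lies in a static lane.
The \emph{node cell} of a node is the crossing of its row with the column of its middle foot.
The three cells above it and diagonally above it are not in $Q$.

\subsection{The polygon}

Let $\chi=1$ in the covering version and $\chi=-1$ in the packing version, and let $\delta=s^3$.
The \emph{nominal square} of the cell $(i,j)$ is the cell translated by $(\chi sj,\,si)$.
Suppose that each lane is moreover moved along itself by $O(\delta)$.
Near a grid vertex, the squares of the four incident cells then look like the quadrants
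\begin{equation}\label{eq:quadrants}
\{x\le\xi,\,y\le\zeta\},\quad\{x\ge\xi,\,y\le\zeta'\},\quad\{x\le\xi',\,y\ge\zeta\},\quad\{x\ge\xi',\,y\ge\zeta'\},
\end{equation}
where $\xi'-\xi=\chi s+O(\delta)$ and $\zeta'-\zeta=s+O(\delta)$.
If $\chi=1$, the quadrants cover the plane, and only the second and third overlap, namely in $[\xi,\xi']\times[\zeta,\zeta']$.
If $\chi=-1$, they are interior-disjoint and leave only the rectangle $[\xi',\xi]\times[\zeta,\zeta']$ empty.

Let $U$ be the union of the nominal squares, where in the packing version we fill the empty rectangles at the interior vertices of $Q$.
By~\eqref{eq:quadrants}, $U$ is a simple orthogonal polygon, and each of its edges has length at least $s$ and lies on a side of a single nominal square.
To give the active lanes some play, we move each vertical edge that lies on a square of an active row, and each horizontal edge that lies on a square of an active column, by the distance $\delta$.
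We move them inwards for covering and outwards for packing.
Call the result $P_0$.

Finally we \emph{bevel} some corners.
A bevel is given by a corner $z$ of $U$, a vector $\nu$ and an offset $b$, which define the half-plane
\[
H=\{p:\nu\cdot(p-z)\le\chi b\}.
\]
In the covering version, $z$ is a concave corner, and we fill the corresponding notch of $P_0$ with a triangle that reaches out to $\partial H$.
In the packing version, $z$ is a convex corner, and we cut off the corresponding corner of $P_0$ along $\partial H$.
Table~\ref{tab:bevels} lists the bevels of an upper comb.
A lower arc gets the bevels of an upper arc, rotated by $180^\circ$; note that this rotation preserves the pattern of nominal squares.
The result is our polygon $P$.

\begin{table}[ht]
\centering
\begin{tabular}{|l|p{5.2cm}|p{3.6cm}|c|c|}
\hline
Bevel & Corner $z$, covering & Corner $z$, packing & $\nu$ & $b$\\
\hline\hline
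First turn & Both the bottom left and the top right corner of the first square & Top left corner of the first square & $(-1,1)$ & $0$\\
\hline
Last turn & Where the right side of the last square meets the top of the column of the last foot & Top right corner of the last square & $(1,\lambda)$ & $c$\\
\hline
Node & Top right corner of the square of the node cell & Top left corner of the square of the node cell & $(-\sigma,1)$ & $0$\\
\hline
\end{tabular}
\caption{The bevels of an upper comb. ``First'' and ``last'' refer to the nominal squares in the active row of the comb, from left to right. Arcs have no node bevel.}
\label{tab:bevels}
\end{table}

Each of the triangles has diameter $O(\delta/\sigma)=O(s^2)$.
Hence $P$ is a simple polygon with $O(k)$ corners and short coordinates, and the symmetric difference of $P$ and $Q$ has area $O(k^2s)$.
For each bevel we have that
\begin{equation}\label{eq:bevel}
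\text{within distance $s/2$ of $z$,}\quad H\subset P\ \text{ (covering)},\qquad P\subset H\ \text{ (packing)}.
\end{equation}

\section{Reading a solution from the squares}\label{sec:sound}

In this section we are given $k$ unit squares that cover $P$ in the covering version, or are packed in $P$ in the packing version.
We show that the network has a solution.

\subsection{Locating the squares}

We measure the angle of a square in $(-\pi/4,\pi/4]$.
A square is \emph{$\epsilon$-close} to an axis-aligned square if the distance between their centres and the absolute value of its angle are at most $\epsilon$.

\begin{lemma}\label{lem:rigid}
The squares can be matched with the cells of $Q$ so that each square is $O(k^4s)$-close to its cell.
\end{lemma}

\begin{proof}
Add all cells outside $Q$ to our family of squares, and let $\psi(p)$ be the number of squares of the family that contain the point $p$.
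The given squares have total area $k=\area Q$, and they cover $P$ or are packed in $P$.
Therefore $\eta=\int|\psi-1|$ is at most twice the area of the symmetric difference of $P$ and $Q$, so $\eta=O(k^2s)$.
We make two observations about families with small $\eta$.

First, let $\epsilon_1$ be a small absolute constant, and suppose that two squares with angles $\theta,\theta'$ are $\epsilon_1$-close to adjacent cells, say $[-1,0]\times[0,1]$ and $[0,1]^2$.
Let $Z=[-\frac14,\frac14]\times[\frac14,\frac34]$.
A third square that meets $Z$ would cover a quarter of a disk of radius $1/4$ centred in $Z$.
The first two squares cover all of this disk except an area of $O(\epsilon_1)$, so this contradicts that $\eta$ is small.
Hence $\psi\ne1$ in the part of $Z$ between the two facing sides, and this part has area at most $\eta$.
The two sides, viewed as linear functions of $y$, then differ by $O(\eta)$ in both value and slope.
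So $|\theta-\theta'|=O(\eta)$, and the $x$-coordinates of the centres differ by $1+O(\eta+|\theta|)$.
The analogous statement holds for vertically adjacent cells.

Second, there is a constant $\epsilon_0\in(0,\epsilon_1]$ with the following property.
If $\eta\le\epsilon_0$, and the left and lower neighbours of a cell each have an $\epsilon_0$-close square, then the cell has an $\epsilon_1$-close square.
If not, take a sequence of counterexamples with $\epsilon_0\to0$, translated so that the cell is $[0,1]^2$.
The number of squares that meet a given disk is uniformly bounded, so a subsequence converges locally to a tiling of the plane by unit squares.
This tiling contains the two neighbours.
The right angle between them at the origin can only be filled by a corner of a single tile, and this tile is $[0,1]^2$, a contradiction.

Now match each cell outside $Q$ with itself, and process the cells $(i,j)$ of $Q$ in order of $i+j$.
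The second observation gives an $\epsilon_1$-close square for the current cell.
Applying the first observation along its row, starting from the cell just outside $Q$, shows that the square has angle $O(k\eta)$ and horizontal error $O(k^2\eta)$.
Applying it along the column gives vertical error $O(k^2\eta)$.
As $k^2\eta=O(k^{-6})$, the square is $\epsilon_0$-close, and the induction can continue.
The $k$ cells of $Q$ get distinct squares, none of which is an added cell.
\end{proof}

From now on we identify each square with its cell.
The \emph{play} of a lane is $\delta$ if it is active and $0$ if it is static.

\begin{lemma}\label{lem:lane}
In a lane with play $d$, every square has angle $O(d)$, and its centre differs from the nominal one by $O(d)$ in the direction of the lane.
\end{lemma}

\begin{proof}
Consider a row at height $j$ whose squares have angles $\theta_1,\dots,\theta_n$; columns are treated in the same way.
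Put $\theta_0=\theta_{n+1}=0$ and $\theta=\max_i|\theta_i|$.
Consider the two lines $y=j+\frac14$ and $y=j+\frac34$.
Near the row, they meet $P$ in segments with the same $x$-range, of length $n-2\chi d$.
They meet the $i$th square in chords of length $\sec\theta_i$, and no other square comes near these segments.

For covering, consider on each line the $n-1$ overlaps of consecutive chords and the two overhangs at the ends.
For packing, consider instead the $n+1$ gaps.
These numbers are nonnegative, and on each line their sum is
\[
2d+\chi\sum_i(\sec\theta_i-1)\le2d+k\theta^2.
\]
For $i=0,\dots,n$, the $i$th numbers on the two lines differ by $|\tan\theta_i-\tan\theta_{i+1}|/2$, and these differences add up to at least $\theta$.
Hence $\theta\le4d+2k\theta^2$.
By Lemma~\ref{lem:rigid} we have $2k\theta\le1/2$, so $\theta\le8d$.
The sum above is then $O(d)$, so every chord, and thus every centre, is within $O(d)$ of its nominal position along the row.
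\end{proof}

Thus every square is $O(\delta)$-close to its nominal square.
A square that is not a crossing is axis-aligned, and it can only be displaced along an active lane.
If it is in an active lane, we define its \emph{value} as $\chi$ times its displacement to the right or upwards.
The value of a foot $i$ is the value of the square $(i,0)$.
All values are $O(\delta)$, and so they lie in $[-s^2,s^2]$.

\subsection{Lanes, turns and nodes}

\begin{lemma}\label{lem:monotone}
The values in an active lane do not increase as we go right or up.
\end{lemma}

\begin{proof}
Consider two consecutive squares with values in a row, and let $u$ and $u'$ be their displacements.
If they are adjacent, the claim is clear.
Otherwise there is a single crossing between them, with some angle $\theta$, and they are at distance $w=1+u'-u$.
For packing, $w\ge\sec\theta\ge1$.
For covering, the crossing square contains an axis-aligned rectangle of size $w\times\frac12$.
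Hence $w\cos\theta+\frac12|\sin\theta|\le1$, which gives $w\le1$ since $\theta$ is small.
Columns are symmetric.
\end{proof}

\begin{lemma}\label{lem:turn}
Consider an upper comb.
Let $u$ and $u'$ be the first and last values in its active row, and let $v$ and $v'$ be the topmost values in the columns of its first and last foot.
Then $u\le v$ and $u'+\lambda v'\ge c$.
\end{lemma}

\begin{proof}
\emph{Covering.}
Translate so that the first square $S$ of the row is nominally $[0,1]^2$.
Its lower neighbour has its top side on $y=v$, and its right neighbour has its left side on $x=1+u$.
By~\eqref{eq:bevel}, the points $(t,t)$ with $t$ slightly larger than $v$, or slightly smaller than $1+u$, are in $P$.
Only $S$ can cover them.
So $S$ contains $(v,v)$ and $(1+u,1+u)$, and as $S$ has diameter $\sqrt2$, we get $u\le v$.

The two squares that form the corner $z$ of the last turn are not crossings, so they are axis-aligned.
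Points slightly above and to the right of $z+(u',v')$ are therefore uncovered.
By~\eqref{eq:bevel} they are outside $H$, and so $u'+\lambda v'\ge c$.

\emph{Packing.}
Let the last square of the row be nominally $[0,1]^2$, and let it have centre $(\frac12+x_0,\frac12+y_0)$ and angle $\theta$.
At height $y$, its left side has the $x$-coordinate
\[
\tfrac12+x_0-\tfrac12\sec\theta-(y-\tfrac12-y_0)\tan\theta.
\]
Because of the left neighbour, this is at least $-u'$ for $y=0.1$ and $y=0.9$.
Hence $x_0\ge-u'+|\theta|/3$, and likewise $y_0\ge-v'+|\theta|/3$.
The top right corner is displaced by $(x_0-\theta/2,\,y_0+\theta/2)+O(\theta^2)$, so~\eqref{eq:bevel} gives
\[
-c\ge-u'-\lambda v'+\Bigl(\frac{1+\lambda}3-\frac{|\lambda-1|}2\Bigr)|\theta|-O(\theta^2).
\]
The coefficient of $|\theta|$ is at least $1/4$ for $\lambda\in[1/2,2]$, so $u'+\lambda v'\ge c$.
The mirror image of this argument, with $\lambda=1$ and $c=0$, applies to the first square and gives $u\le v$.
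\end{proof}

\begin{lemma}\label{lem:node}
Let the left, lower and right neighbours of a node cell have the values $\ell$, $m$ and $-r$.
Then $\ell,m,r$ satisfy~\eqref{eq:node}.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:monotone} gives $\ell+r\ge0$, so $\varphi=\varphi(\ell,r)\ge0$.
Let the square $S$ of the node cell be nominally $[0,1]^2$, and let $\theta$ be its angle.
Put $e=(\cos\theta,\sin\theta)$ and $e^\perp=(-\sin\theta,\cos\theta)$.

\emph{Covering.}
The left, lower, lower right and right neighbours of $S$ are
\begin{gather*}
[\ell-1,\ell]\times[-s,1-s],\qquad[-s,1-s]\times[m-1,m],\\
[1-s,2-s]\times[s-1,s],\qquad[1-r,2-r]\times[s,1+s].
\end{gather*}
Each of the points
\[
p_1=(\ell,m),\qquad p_2=(1-s,m),\qquad p_3=(1-r,1-r)
\]
is a limit of points of $P$ that only $S$ can cover; for $p_3$ we use~\eqref{eq:bevel}.
Hence $(p_3-p_1)\cdot e\le1$ and $(p_3-p_2)\cdot e^\perp\le1$, that is,
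\begin{equation}\label{eq:covernode}
(1-\ell-r)\cos\theta+(1-r-m)\sin\theta\le1\qquad\text{and}\qquad-m\le V(\theta,r).
\end{equation}
The equation $W(\varphi,r)=\ell+r$ can be rewritten as
\begin{equation}\label{eq:tight}
(1-\ell-r)\cos\varphi+(1-r+f(\ell,r))\sin\varphi=1.
\end{equation}
Suppose that $-m>f(\ell,r)=V(\varphi,r)$.
Then $\theta>\varphi\ge0$ by Lemma~\ref{lem:f}(a).
The left-hand side of the first inequality in~\eqref{eq:covernode} is increasing in $\theta$ for small $\theta$, so it is strictly larger than the left-hand side of~\eqref{eq:tight}.
This is a contradiction.

\emph{Packing.}
Write $S=\{p:\alpha\le p\cdot e\le\alpha+1,\ \beta\le p\cdot e^\perp\le\beta+1\}$.
The top right corner of the left neighbour, the top left corner of the lower neighbour and the bottom left corner of the right neighbour are
\[
p_1=(-\ell,1-s),\qquad p_2=(s,-m),\qquad p_3=(1+r,s).
\]
Each of them is within $O(\delta)$ of a side of $S$ and at least $s/2$ from the ends of that side, and none is interior to $S$.
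Therefore
\[
p_1\cdot e\le\alpha\le p_3\cdot e-1\qquad\text{and}\qquad p_2\cdot e^\perp\le\beta.
\]
The inequality $(p_3-p_1)\cdot e\ge1$ says that $W(\theta,r)\le\ell+r$, so $\theta\le\varphi$.
The top left corner of $S$ is $\alpha e+(\beta+1)e^\perp$.
For $\nu=(-\sigma,1)$ we have $\nu\cdot e<0<\nu\cdot e^\perp$, because $\theta=O(s^3)$.
So~\eqref{eq:bevel} gives
\begin{equation}\label{eq:packnode}
1\ge\alpha(\nu\cdot e)+(\beta+1)(\nu\cdot e^\perp)\ge(p_3\cdot e-1)(\nu\cdot e)+(p_2\cdot e^\perp+1)(\nu\cdot e^\perp).
\end{equation}
The last expression is the left-hand side of~\eqref{eq:V} with $v=-m$.
Hence $-m\le V(\theta,r)\le V(\varphi,r)=f(\ell,r)$.
\end{proof}

\begin{lemma}\label{lem:sound}
The values of the feet give a solution of the network.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:monotone}, the value of a foot is at least the topmost value in its column.
For an upper arc, in the notation of Lemma~\ref{lem:turn}, we have $v+\lambda v'\ge u+\lambda v'\ge u'+\lambda v'\ge c$, so its feet satisfy~\eqref{eq:arc}.
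A rotation by $180^\circ$ negates all values and gives~\eqref{eq:arc} for the lower arcs.

For a node, let $\ell,m,r$ be as in Lemma~\ref{lem:node}.
Then $\ell\le u\le v$ and $r\le-u'\le v'$, and $m$ is the topmost value in the middle column.
So the three feet have values at least $\ell$, $m$ and $r$.
Since $f$ is increasing, they satisfy~\eqref{eq:node}.
Finally, the inequalities of the arcs imply those of the edges.
\end{proof}

\section{Constructing the pieces from a solution}\label{sec:complete}

\begin{lemma}\label{lem:complete}
Suppose that the network has a small solution.
In the covering version, $P$ can be partitioned into $k$ small pieces, each a simple polygon with $O(1)$ corners.
In the packing version, $k$ unit squares can be packed in $P$.
\end{lemma}

\begin{proof}
Extend the solution to all feet as in Section~\ref{sec:combs}.
We give each active column the value of its foot.
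The row of an upper arc gets the value of its left foot, and the row of a lower arc that of its right foot.
The row of a node with feet $\ell,m,r$ gets the value $\ell$ to the left of the node cell and $-r$ to the right of it.
Static lanes get the value $0$.
For each cell that is not a node cell, we translate the nominal square by $\chi(u,v)$, where $u$ and $v$ are the values of its row and column.

These translations are $O(s^4)$, which is less than $\delta$.
By~\eqref{eq:quadrants} and the definition of $P_0$, the translated squares cover $P_0$ except at the node cells in the covering version, and they are packed in $P_0$ in the packing version.
At the bevel of a turn, the corner $z$ moves by $\chi(u,v)$, where $u$ and $v$ are the values of the row and column that meet there.
Our choice of values and~\eqref{eq:arc} give $\nu\cdot(u,v)\ge b$.
So the added triangle is covered, or the removed triangle is avoided.

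It remains to handle a node cell.
We use the notation of Lemma~\ref{lem:node} and choose the angle $\theta=\varphi(\ell,r)$, so that $0\le\theta=O(s^4)$ and $-m\le V(\theta,r)$.

\emph{Packing.}
Choose $\alpha=p_1\cdot e=p_3\cdot e-1$ and $\beta=p_2\cdot e^\perp$.
As $\theta\ge0$, the lines through the left, bottom and right sides of $S$ separate $S$ from the three neighbours.
The square $S$ is $O(s^4)$-close to its nominal square.
It is therefore contained in $P_0$ and avoids all remaining squares, which are at distance at least $s/2$.
The function $p\mapsto\nu\cdot p$ is maximized over $S$ at the top left corner.
There it equals the last expression in~\eqref{eq:packnode}, which is at most $1$ since $-m\le V(\theta,r)$.
Hence $S\subset P$.

\emph{Covering.}
The part of $P$ that is left at the node cell is the simple polygon $R$ with corners
\begin{gather*}
p_1=(\ell,m),\quad p_2=(1-s,m),\quad(1-s,s),\quad(1-r,s),\quad p_3=(1-r,1-r),\\
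(1-\delta,1-\delta),\quad(\delta,1-\delta),\quad(\delta,1-s),\quad(\ell,1-s).
\end{gather*}
Recall that $\theta\ge0$ and that $\theta,\ell,m,r$ are all much smaller than $\delta$.
So $p_1$ and $p_3$ are extreme points of $R$ in the directions $-e$ and $e$, while $p_2$ and $p_3$ are extreme in the directions $-e^\perp$ and $e^\perp$.
Both inequalities in~\eqref{eq:covernode} hold, the first by~\eqref{eq:tight} and $-m\le f(\ell,r)$.
Thus $R$ fits in a unit square with angle $\theta$, and we use $R$ as a piece.

For every other cell, the piece is the intersection of its square with $P$, except that each overlap rectangle from~\eqref{eq:quadrants} goes to the lower of its two squares only.
Within $P_0$, such a piece is a square from which we have removed strips of width $O(\delta)$ along the exposed parts of its sides, and possibly a rectangle of size about $s\times s$ at its bottom right corner.
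Each bevel triangle is shared between the two cells that form its corner, and each share is a convex polygon attached to the rest of its piece along a side of the triangle.
So all $k$ pieces are simple polygons with $O(1)$ corners.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:cover} and~\ref{thm:pack}]
The polygon $P$ is constructed in polynomial time, and its coordinates have $O(\log(1/s))=O(\log k)$ bits.
If $\Phi$ is satisfiable, Lemmas~\ref{lem:network} and~\ref{lem:complete} give the partition or the packing.
If $k$ unit squares cover $P$ or are packed in $P$, respectively, then $\Phi$ is satisfiable by Lemmas~\ref{lem:sound} and~\ref{lem:network}.
A partition is a piece cover, and a piece cover gives a square cover, so all four problems are $\ER$-hard.

A problem is in $\ER$ if its solutions can be verified in polynomial time on a real RAM, given a witness of polynomially many real numbers~\cite{EHM}.
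Our witness consists of the corners of the $k$ squares.
For piece covers, it also specifies a connected component of the intersection of each square with $P$, as we may assume that the pieces are maximal.
In each case the witness can be checked by computing the overlay of the squares and $P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bits}]
Apply the construction to satisfiable instances of increasing length.
As $|\area P-k|<1$, the optimum is $k$.
Any cover or packing with $k$ squares gives a solution of the saddle system, in which $\eps$ is the value of the port $\ell$ of a positive tap, and hence of some foot $i$.
The square $(i,0)$ is axis-aligned, and its bottom side is at height $si+\chi\eps$, where $0<\eps\le2^{-M}$ by Lemma~\ref{lem:saddle}.
Since $1/s$ is an integer, this height is irrational or has denominator at least $s2^M=2^{2^{k^{\Omega(1)}}}$.

Given an optimal partition, choose a unit square around each piece.
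Slide the square $(i,0)$ upwards until its bottom side contains a corner of its piece.
We still have a cover, so the same conclusion applies to the height of that corner.
\end{proof}

\section{Open questions}

We have not shown that the partitioning problem belongs to $\ER$.
It does if the pieces must be simple polygons and a bound on their number of corners is given in unary, and that version is then $\ER$-complete by Theorem~\ref{thm:cover}.
Is there always an optimal partition with polynomially many corners?

Our polygons have many concave corners.
It would be interesting to know whether the problems remain $\ER$-hard for convex polygons.

Finally, the reduction depends on the saddle that a tilting square provides.
For pieces that must fit in a unit disk or have diameter at most $1$, the size constraint is a convex condition on the corners of a piece, and we see no way of obtaining a saddle.
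Are these variants from~\cite{AR} easier than the one with rotated squares?

\end{document}
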